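\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[text={16cm,22cm}]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Realizing the Chern classes of rank two bundles on $\CP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $n$, which pairs of integers are the Chern classes of a topological complex vector bundle of rank two on $\CP^n$. The Schwarzenberger conditions are sufficient, apart from one known extra congruence for $n=5$. We show that the obstructions have Adams filtration above the vanishing line for $S^3$. As an application, we prove the Feder--Gitler conjecture on self-maps of $\HP^n$ for all odd degrees.
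\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $E$ be a topological complex vector bundle of rank two on $\CP^n$, with $n\geq 2$. Regard its Chern classes as integers $c_1,c_2$, let $\alpha,\beta$ be the roots of $T^2-c_1T+c_2$, and put $\Delta=c_1^2-4c_2$. The class of $E$ in $K(\CP^n)=\Z[z]/(z^{n+1})$ is $(1+z)^\alpha+(1+z)^\beta$. This gives the \emph{Schwarzenberger conditions} \cite[Appendix One]{Hir}:
\begin{equation}\tag{$S_n$}
\binom{\alpha}{j}+\binom{\beta}{j}\in\Z\qquad\text{for all }j\leq n.
\end{equation}

These conditions are the standard first test in the search for indecomposable algebraic bundles of rank two, which by Hartshorne's conjecture \cite{Har} should not exist for $n\geq 7$. They guarantee a stable bundle with the given Chern classes. The obstructions to finding one of rank two lie in the groups $\pi_{2j-2}(S^3)$ for $3\leq j\leq n$, and these groups are unknown for large $j$.

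The existence problem has been solved for $n\leq 6$ by computing in these groups. Through the work of Atiyah and Rees \cite{AR} and Switzer \cite{Swi}, it is known that $(S_n)$ suffices for $n\leq 4$, while for $n=5$ a further congruence is needed; Switzer also treats $n=6$. See \cite[Chapter I, \S 6]{OSS} for a survey. Rees \cite{Rees} and Smith \cite{Smi} constructed families of indecomposable bundles in higher dimensions, and the recent work of Hu \cite{Hu} and Opie \cite{Opie} concerns bundles whose rank is at least about $n/2$. To our knowledge, the Chern classes of rank two bundles had not been determined for any $n\geq 7$.

\subsection{Results}
We solve the existence problem in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\geq 2$ and $c_1,c_2\in\Z$. For $n\neq 5$, there is a topological complex vector bundle of rank two on $\CP^n$ with Chern classes $c_1,c_2$ if and only if $(S_n)$ holds. For $n=5$, there is one if and only if $(S_5)$ holds and $\Delta\not\equiv 20 \pmod{32}$.
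\end{theorem}

In particular, for $n\geq 6$ topology places no restriction on the Chern classes of an algebraic rank two bundle beyond $(S_n)$.

The criterion has a closed form. For a prime $p$, put $m_p=\infty$ if $\alpha,\beta\in\Z_p$. Otherwise $F=\Q_p(\sqrt\Delta)$ is a quadratic field, and $\Z_p[\alpha]=\Z_p+p^b\mathcal O_F$ for a unique $b\geq 0$. Put
\begin{equation}\label{eq:mp}
m_p=\begin{cases} p^b(p+1)&\text{if $F$ is unramified,}\\ 2p^{b+1}&\text{if $F$ is ramified,}\end{cases}
\end{equation}
with one exception: if $p=2$, $F$ is unramified and $b=1$, put $m_2=5$ instead of $6$. The exception occurs exactly when $\Delta\equiv 20\pmod{32}$.

\begin{theorem}\label{thm:local}
A bundle as in Theorem \ref{thm:main} exists if and only if $n<m_p$ for every prime $p$.
\end{theorem}

Sections \ref{sec:arith}--\ref{sec:construct} are devoted to these two theorems. In Section \ref{sec:HP} we apply the same method to maps $\HP^n\to\HP^n$, whose \emph{degree} is the integer by which they act on $H^4$. Feder and Gitler \cite{FG} showed that the degree $k$ satisfies
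\begin{equation}\label{eq:FG}
\prod_{i=0}^{j-1}(k-i^2)\equiv 0 \mod \begin{cases}(2j)!& j\text{ even}\\ (2j)!/2& j\text{ odd}\end{cases}\qquad\text{for }1\leq j\leq n,
\end{equation}
and conjectured the converse. The conjecture is known for $n\leq 5$ and for $n=\infty$; see \cite{McG,Gra,GS,Sul}.

\begin{theorem}\label{thm:FG}
Let $k$ satisfy \eqref{eq:FG}. For every odd prime $p$ there is a map $\HP^n\to(\HP^\infty)^\wedge_p$ of degree $k$. If $k$ is odd, then $k$ is the degree of a self-map of $\HP^n$.
\end{theorem}

\begin{remark}
For even $k$, the $2$-primary part of the Feder--Gitler conjecture is not settled here. We also do not count the bundles with given Chern classes.
\end{remark}

\subsection{Sketch of the proof}
We follow the strategy by which Pedersen and Senger \cite{PS} split Madsen--Tillmann spectra. They factor an obstruction through a long chain of maps which, by the Thom isomorphism, vanish in cohomology. The obstruction then has high Adams filtration, and a vanishing line forces it to be zero. Their chain comes from the connective covers of $BO$. Ours comes from the $p$th power map of $\CP^\infty$, which on the pair $(\CP^\infty,\CP^{m-1})$ is a composite of $m$ maps that vanish in mod $p$ cohomology.

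Suppose we have a $p$-adic bundle on $\CP^{m-1}$ whose obstruction to extending over $\CP^\infty$ has unstable Adams filtration at least $h$. Pulling back along the $p$th power map multiplies $\alpha$ and $\beta$ by $p$ and raises the filtration to $h+m$. By the vanishing line for $S^3$, the new bundle extends over more cells, and we can arrange that the filtration stays at $h+m$ while it does so. We then repeat. Because the filtration is carried from one round to the next, $m$ is multiplied by exactly $p$ each time, which matches \eqref{eq:mp}.

Several ingredients have precedents. Fibrewise power maps were played against the stable vanishing line by Kreck and Traving \cite[\S 8]{Kre}. Similar arguments were used to construct equivariant maps of spheres by Stolz \cite{Sto}, Meyer \cite{Mey} and Crabb \cite{Cra}. Granja \cite{Gra} used the unstable Adams spectral sequence to construct self-maps of $\HP^4$ and $\HP^5$.

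\subsection{Conventions}
When a prime $p$ is fixed, $\nu$ denotes the $p$-adic valuation, $q=2p-2$, and $Y=BU(2)^\wedge_p$. A map $\CP^n\to Y$ has Chern classes in $\Z_p$. Such maps can be tensored with $p$-adic line bundles, which adds the same element of $\Z_p$ to both roots. We write $L$ for the Hopf line bundle on $\CP^\infty$ and $L^p$ for its $p$th tensor power.

\section{The bounds $m_p$}\label{sec:arith}
This section proves that the conditions in Theorems \ref{thm:main} and \ref{thm:local} are necessary, and reduces their sufficiency to one prime at a time.

Put $y=z^2/(1+z)$ and $k=\Delta/4$. Then
\begin{equation}\label{eq:cheb}
(1+z)^\alpha+(1+z)^\beta=(1+z)^{c_1/2}\sum_{j\geq 0}a_j(k)\,y^j,\qquad a_j(k)=\frac{2}{(2j)!}\prod_{i=0}^{j-1}(k-i^2).
\end{equation}
When $k$ is the square of an integer, this is the usual expansion of a Chebyshev polynomial. The general case follows because all coefficients are polynomials in $c_1$ and $k$.

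\begin{lemma}\label{lem:bound}
If $(S_n)$ holds and $\alpha\notin\Z_p$, then $n$ is smaller than the right hand side of \eqref{eq:mp}.
\end{lemma}
\begin{proof}
Suppose first that $p=2$ and $c_1$ is odd. Then $c_2$ is odd, $F$ is unramified and $b=0$. The number
\[
6\left(\tbinom{\alpha}{3}+\tbinom{\beta}{3}\right)=c_1(c_1-1)(c_1-2)-3c_1c_2+6c_2
\]
is odd, so $n<3$.

In all other cases $(1+z)^{c_1/2}$ is a unit of $\Z_p[[z]]$, so $(S_n)$ implies $a_j(k)\in\Z_p$ for $2j\leq n$. We can write $k=p^{2r}u$ as in the following table.
\[
\begin{array}{l|c|c|c}
 & r & u & j\\ \hline
p\text{ odd, unramified} & b & \text{a non-square unit} & (p+1)/2\\
p\text{ odd, ramified} & b & \nu(u)=1 & p\\
p=2\text{, ramified} & b & u\equiv 2,3 \bmod 4 & 2\\
p=2\text{, unramified} & b-1 & u\equiv 5\bmod 8 & 3
\end{array}
\]
In each row, the formula for $a_j$ gives $\nu(a_j(u))=-1$.

For any $u$ and $j$ we have $\nu(a_{pj}(p^2u))=\nu(a_j(u))$. Indeed, the factors $p^2u-i^2$ with $p\nmid i$ are units, the other factors are $p^2(u-i^2)$ for $0\leq i<j$, and $\nu((2pj)!)=2j+\nu((2j)!)$. Hence $a_{p^rj}(k)\notin\Z_p$ and $n<2p^rj$. In each row, $2p^rj$ is the right hand side of \eqref{eq:mp}.
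\end{proof}

The next lemma is due to Switzer \cite{Swi}. We include a short proof.

\begin{lemma}\label{lem:five}
No rank two bundle on $\CP^5$ has $\Delta\equiv 20\pmod{32}$.
\end{lemma}
\begin{proof}
Let $E$ be such a bundle. Then $c_1$ is even, so after twisting we may assume that $c_1=0$ and that $E$ is a quaternionic line bundle. Since $\pi_{11}BSp=0$, it extends to a virtual quaternionic bundle $W$ on $\CP^6$.

Let $T=\sum_{j\leq 3}a_j(k)y^j\in K(\CP^6)\otimes\Q$. The underlying complex class of $W$ is $T+\varepsilon y^3$ for some $\varepsilon\in\Q$. Since $a_1(k)$ and $a_2(k)$ are integers, so is $a_3(k)+\varepsilon$. From $T^2-\psi^2T=2$ we get
\[
\lambda^2W-1=\tfrac12(W^2-\psi^2W)-1=-30\varepsilon y^3 .
\]
The class $\lambda^2W-1$ is real and vanishes in $KO(\CP^5)$, so it comes from $\widetilde{KO}(S^{12})$. Its complexification is therefore an even multiple of $y^3=z^6$. Thus $15\varepsilon\in\Z$, and $a_3(k)$ is a $2$-adic integer. This is impossible, since $k\equiv 5\pmod 8$.
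\end{proof}

\begin{lemma}\label{lem:glue}
Let $X$ be a finite complex. Classes in $H^2(X;\Z)$ and $H^4(X;\Z)$ are the Chern classes of a rank two bundle if, for every prime $p$, they are the Chern classes of a map $X\to BU(2)^\wedge_p$.
\end{lemma}
\begin{proof}
The map $(c_1,c_2)\colon BU(2)\to K(\Z,2)\times K(\Z,4)$ is a rational equivalence of simply connected spaces of finite type. By the arithmetic square \cite{Sul,BK}, it is the homotopy pullback of the product of its $p$-completions.
\end{proof}

\section{The Adams tower of $BU(2)$}\label{sec:tower}
From now on a prime $p$ is fixed. We recall the tower in which the obstruction theory takes place, and then establish the vanishing lines that we need.

\begin{constr}
Let $Y_h$ be the $(h-1)$st partial totalization of the Bousfield--Kan $\F_p$-resolution of $BU(2)$, with $Y_0=*$. By \cite{BK}, we have $Y=\lim_h Y_h$, and $Y_{h+1}\to Y_h$ is a principal fibration whose fibre $K_h$ is a simply connected simplicial $\F_p$-vector space of finite type. In particular $K_h$ and its classifying space are products of mod $p$ Eilenberg--MacLane spaces.

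Let $F_h$ be the fibre of $Y\to Y_h$. There are fibre sequences $F_{h+1}\to F_h\to K_h$, with boundary maps $\partial\colon\pi_{d+1}K_h\to\pi_dF_{h+1}$. The resulting spectral sequence is the unstable Adams spectral sequence of $BU(2)$. Its $E_1$-term in filtration $h$ is $\pi_*K_h$.
\end{constr}

Let $\Lambda$ be the lambda algebra, and let $\Lambda(d)$ be the subcomplex that computes the unstable $E_2$-term of $S^d$ \cite[\S 3.3]{Rav}. We index homology by the filtration $s$ and the stem $i$, and put
\[
E^{s,i}=H^{s,i}\Lambda(3).
\]

\begin{lemma}\label{lem:E2}
For $i>0$, the $E_2$-term for $BU(2)$ in filtration $s$ and homotopy degree $i+4$ is $E^{s,i}$. In these degrees, suspension and the map $S^4\to BSU(2)\to BU(2)$ identify the spectral sequence with that of $S^3$.
\end{lemma}
\begin{proof}
For a space with polynomial cohomology on even classes, the $E_2$-term is the unstable Ext of the desuspended module of indecomposables \cite{Bou}, \cite[\S 2]{Mil}. For $BU(2)$ this module is the direct sum of trivial modules in degrees $1$ and $3$. The first summand contributes only in homotopy degree $2$. The second contributes $H\Lambda(3)$, and comes from $S^3$.
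\end{proof}

We will compare $\Lambda(3)$ with the mod $p$ Moore spectrum. Let $M(d)$ be the mapping cone of left multiplication on $\Lambda(d)$ by the generator of $\Lambda$ in stem $0$. Then $M=M(\infty)$ computes the stable $E_2$-term of the Moore spectrum. For odd $p$, put $e(0)=0$ and $e(s)=qs-1$ for $s\geq 1$. For $p=2$, put
\[
e(4\ell)=8\ell,\quad e(4\ell+1)=8\ell+1,\quad e(4\ell+2)=8\ell+2,\quad e(4\ell+3)=8\ell+4 .
\]
We use the following stable facts; see \cite{Ada} and \cite[\S 3.4]{Rav}.
\begin{itemize}
\item[(A1)] $H^{s,i}M=0$ for $i<e(s)$. For odd $p$ this already holds on the $E_1$-page of the May spectral sequence.
\item[(A2)] For $p=2$ and $i>0$, the group $H^{s,i}\Lambda$ vanishes if $s\geq 4\ell+2$ and $i\leq 8\ell+1$. It also vanishes if $s\geq 4$ and $i\leq 3$.
\item[(A3)] For $p=2$, we have $H^{4\ell,8\ell}M\cong\F_2$ and $H^{4\ell+1,8\ell+1}\Lambda=\F_2\{P^\ell h_1\}$. The classes $P^\ell h_1$ and $h_1P^\ell h_1$ survive to nonzero elements of the $E_\infty$-page for the sphere spectrum.
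\end{itemize}

Write $C[a,b]$ for the complex $C$ with filtration raised by $a$ and stem raised by $b$. Define $W(r)$ by
\[
\Lambda(2r+1)/\Lambda(2r-1)=W(r)[1,qr-1].
\]
In the admissible basis, $W(r)$ is the sum of $\Lambda(2pr-1)$ and $\Lambda(2pr+1)[0,1]$. Restricting the second summand to $\Lambda(2pr-1)[0,1]$ gives a short exact sequence of complexes (see \cite{Mah} for $p=2$ and \cite{HM} for odd $p$)
\begin{equation}\label{eq:W}
0\to M(2pr-1)\to W(r)\to W(pr)[1,qpr]\to 0 .
\end{equation}

\begin{lemma}\label{lem:W}
Suppose that $p$ is odd or that $r\geq 2$. Then $H^{s,i}W(r)=0$ for $i<e(s)$.
\end{lemma}
\begin{proof}
We argue by induction on $s$, for all such $r$ at once. The complex $M/M(2pr-1)$ has a filtration with quotients $W(j)[1,qj-1]$ and $W(j)[1,qj]$ for $j\geq pr$. Suppose that $H^{s,i}W(r)\neq 0$. By \eqref{eq:W}, one of the groups
\[
H^{s,i}M,\qquad H^{s-1,i+1}\bigl(M/M(2pr-1)\bigr),\qquad H^{s-1,i-qpr}W(pr)
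\]
is nonzero. By (A1) and the inductive hypothesis, we get respectively
\[
i\geq e(s),\qquad i\geq qpr-2+e(s-2),\qquad i\geq qpr+e(s-1).
\]
The differences $e(s)-e(s-2)$ and $e(s)-e(s-1)$ are at most $2q$ for odd $p$, and at most $6$ for $p=2$. Under our hypothesis they are therefore at most $qpr-2$. So $i\geq e(s)$ in each case.
\end{proof}

The omitted case $p=2$, $r=1$ is covered by a theorem of Mahowald \cite{Mah}, which gives an isomorphism $HW(1)\cong HM$ above a line of slope $\frac15$; see also \cite{CM}. We need only the following part of it:
\begin{equation}\label{eq:mahowald}
H^{s,i}W(1)\cong H^{s,i}M\qquad\text{for }p=2,\ s\geq 8,\ i\leq 2s .
\end{equation}

\begin{lemma}\label{lem:vanish}
Let $i>0$.
\begin{enumerate}
\item If $p$ is odd, then $E^{s,i}=0$ for $i<qs-2$.
\item If $p=2$, then $E^{s,i}=0$ when $s\geq 4\ell+2$ and $i\leq 8\ell+1$, and also when $s\geq 4$ and $i\leq 3$.
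\item If $p=2$ and $\ell\geq 2$, then $E^{4\ell+1,i}=0$ for $i\leq 8\ell$. Stabilization maps $E^{4\ell+1,8\ell+1}$ isomorphically onto $\F_2\{P^\ell h_1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Lambda(1)$ lies in stem $0$, we have $E^{s,i}=H^{s-1,i-q+1}W(1)$. Part (1) follows from Lemma \ref{lem:W}.

For $p=2$, the complex $\Lambda/\Lambda(3)$ has a filtration with quotients $W(j)[1,2j-1]$ for $j\geq 2$. By Lemma \ref{lem:W}, its homology vanishes for $i<3+e(s-1)$. Hence $E^{s,i}\to H^{s,i}\Lambda$ is injective for $i<2+e(s-2)$ and surjective for $i<3+e(s-1)$. Injectivity and (A2) give part (2).

By \eqref{eq:mahowald}, (A1) and (A3), the group $E^{4\ell+1,i}$ is zero for $i\leq 8\ell$ and has order two for $i=8\ell+1$. In the latter case it surjects onto $H^{4\ell+1,8\ell+1}\Lambda$, which gives part (3).
\end{proof}

\section{Constructing the bundles}\label{sec:construct}
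We keep track of a bundle on a skeleton together with the Adams filtration of the obstruction to extending it.

\begin{definition}
Let $h\geq 1$ and $m\geq 3$. An \emph{$(h,m)$-approximation} for $(c_1,c_2)\in\Z_p^2$ is a commutative square
\[
\begin{tikzcd}
\CP^{m-1}\ar[r,"f"]\ar[d,hook] & Y\ar[d]\\
\CP^\infty\ar[r,"g"] & Y_h
\end{tikzcd}
\]
in which $f$ has Chern classes $c_1,c_2$.
\end{definition}

Such a square makes sense with any pair $(B,A)$ in place of $(\CP^\infty,\CP^{m-1})$. The obstruction to lifting $g$ to $Y_{h+1}$ relative to $A$ is an element of
\begin{equation}\label{eq:obs}
\prod_d H^{d+1}(B,A;\pi_dK_h),
\end{equation}
and it is natural in the pair. The next three lemmas produce a first approximation, increase $h$, and increase $m$.

\begin{lemma}\label{lem:start}
Every $(c_1,c_2)\in\Z_p^2$ has a $(1,3)$-approximation. If $p$ divides both $c_1$ and $c_2$, it has a $(2,3)$-approximation.
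\end{lemma}
\begin{proof}
The map $Y\to K(\Z_p,2)\times K(\Z_p,4)$ is $5$-connected, so there is a map $f\colon\CP^2\to Y$ with the given Chern classes. The space $Y_1$ is a product of mod $p$ Eilenberg--MacLane spaces, and every cohomology class of $\CP^2$ extends to $\CP^\infty$. Hence $g$ exists.

If $p$ divides $c_1$ and $c_2$, then $f$ is zero in reduced mod $p$ cohomology, so we may take $g$ nullhomotopic. Then $g$ lifts to $Y_2$, so the obstruction \eqref{eq:obs} vanishes in the absolute cohomology of $\CP^\infty$. The cohomology of $(\CP^\infty,\CP^2)$ injects into that of $\CP^\infty$, so the obstruction itself is zero.
\end{proof}

\begin{lemma}\label{lem:frob}
If $(c_1,c_2)$ has an $(h,m)$-approximation, then $(pc_1,p^2c_2)$ has an $(h+m,m)$-approximation.
\end{lemma}
\begin{proof}
For $0\leq r\leq m$, let $(D_r,S_r)$ be the disc and sphere bundles of
\[
L^{\oplus r}\oplus (L^p)^{\oplus(m-r)}
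\]
over $\CP^\infty$, formed with the maximum norm. Then $(D_m,S_m)\simeq(\CP^\infty,\CP^{m-1})$. The pair $(D_0,S_0)$ is the pullback of $(D_m,S_m)$ along the map $[p]\colon\CP^\infty\to\CP^\infty$ that classifies $L^p$. Raising one coordinate at a time to the $p$th power gives maps of pairs
\[
(D_m,S_m)\to(D_{m-1},S_{m-1})\to\dots\to(D_0,S_0)\to(D_m,S_m),
\]
whose composite covers $[p]$. Each of the first $m$ maps covers the identity and has degree $p$ on fibres. By the Thom isomorphism, it is zero in relative mod $p$ cohomology.

Pull the given square back to $(D_0,S_0)$. Suppose inductively that we have a square on $(D_r,S_r)$ with lower right corner $Y_{h+r}$. Its obstruction \eqref{eq:obs} pulls back to zero on $(D_{r+1},S_{r+1})$, so there we obtain a square with corner $Y_{h+r+1}$. After $m$ steps we have an $(h+m,m)$-approximation. Its Chern classes are those of $f$ pulled back along $[p]$.
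\end{proof}

Let $\phi\colon S^{2m-1}\to\CP^{m-1}$ be the Hopf map, which attaches the next cell. Given an $(h,m)$-approximation, the restriction of $g$ to this cell defines a class
\[
o\in\pi_{2m}(Y_h,Y)=\pi_{2m-1}F_h
\]
that maps to $f\circ\phi\in\pi_{2m-1}Y$. Its image in $\pi_{2m-1}K_h$ is an infinite cycle. By Lemma \ref{lem:E2}, this cycle defines a class $[o]\in E^{h,2m-5}$, which represents $f\circ\phi$ in the spectral sequence.

\begin{lemma}\label{lem:extend}
Suppose that $[o]=0$ and that $E^{s,2m-5}=0$ for all $s>h$. Then $(c_1,c_2)$ has an $(h,m+1)$-approximation.
\end{lemma}
\begin{proof}
Since $[o]=0$, there is an $a\in\pi_{2m}K_{h-1}$ such that $o-\partial a$ lifts to $F_{h+1}$. For $s>h$, any element of $\pi_{2m-1}F_s$ can be changed by an element of $\partial(\pi_{2m}K_{s-1})$ so that it lifts to $F_{s+1}$, because $E^{s,2m-5}=0$. This change does not affect its image in $\pi_{2m-1}F_{s-1}$. Thus $o-\partial a$ lifts to every $F_s$. The groups $\pi_{2m-1}F_s$ are finite and have inverse limit zero, so $o=\partial a$.

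The space $K_{h-1}$ is a product of Eilenberg--MacLane spaces, so $-a$ extends from the bottom cell $S^{2m}$ to a map $\CP^\infty/\CP^{m-1}\to K_{h-1}$. Let this map act on $g$ through the principal action of $K_{h-1}$ on $Y_h$. The result agrees with $g$ on $\CP^{m-1}$, and its obstruction class is $o-\partial a=0$. Its restriction to $\CP^m$ therefore lifts to $Y$, extending $f$.
\end{proof}

Note that Lemma \ref{lem:extend} does not lower $h$. We now alternate it with Lemma \ref{lem:frob}, first at odd primes.

\begin{proposition}\label{prop:odd}
Let $p$ be odd, $(c_1,c_2)\in\Z_p^2$ and $b\geq 0$. There is a map $\CP^{m-1}\to Y$ with Chern classes $p^bc_1$ and $p^{2b}c_2$ for $m=p^b(p+1)$. If $p$ divides $c_1$ and $c_2$, there is one for $m=2p^{b+1}$.
\end{proposition}
\begin{proof}
Put $m(h)=(p-1)h+2$. If $m<m(h)$, then $2m-5<qh-2$. By Lemmas \ref{lem:vanish}(1) and \ref{lem:extend}, any $(h,m)$-approximation with $m\leq m(h)$ therefore gives an $(h,m(h))$-approximation.

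Applied to Lemma \ref{lem:start}, this gives a $(1,p+1)$-approximation in general, and a $(2,2p)$-approximation in the divisible case. Each use of Lemma \ref{lem:frob} then replaces $h$ by $h+m(h)=ph+2$. Since $m(ph+2)=p\,m(h)$, the result follows by induction on $b$.
\end{proof}

At $p=2$, one family of obstructions lies on the edge of the spectral sequence and needs a separate argument.

\begin{lemma}\label{lem:edge}
Let $p=2$ and $\ell\geq 2$, and let $c_1$ be even. If $(c_1,c_2)$ has a $(4\ell+1,m)$-approximation with $m\leq 4\ell+3$, then it has a $(4\ell+1,4\ell+4)$-approximation.
\end{lemma}
\begin{proof}
By parts (2) and (3) of Lemma \ref{lem:vanish}, we can apply Lemma \ref{lem:extend} until $m=4\ell+3$. For the last step, it suffices to show that $[o]\in E^{4\ell+1,8\ell+1}$ is zero.

Suppose it is not. By Lemmas \ref{lem:E2} and \ref{lem:vanish}(3), the element $f\circ\phi$ of $\pi_{8\ell+5}Y\cong\pi_{8\ell+4}(S^3)^\wedge_2$ stabilizes to a class detected by $P^\ell h_1$. By (A3), we have $f\circ\phi\circ\eta\neq 0$.

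On the other hand, let $\iota$ generate $\pi_2\CP^{m-1}$. Since $m-1$ is even, the Whitehead product $[\phi,\iota]$ equals $\phi\circ\eta$ \cite{BJS}. Tensoring $f$ with a line bundle does not change $f\circ\phi$, and since $c_1$ is even we may use this to arrange that $f\circ\iota=0$. Then
\[
f\circ\phi\circ\eta=[f\circ\phi,f\circ\iota]=0,
\]
which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:two}
Let $p=2$, $(c_1,c_2)\in\Z_2^2$ and $b\geq 0$. There is a map $\CP^{m-1}\to Y$ with Chern classes $2^bc_1$ and $4^bc_2$, where $m=3\cdot 2^b$ if $b\neq 1$ and $m=5$ if $b=1$. If $c_1$ and $c_2$ are even, there is one for $m=2^{b+2}$.
\end{proposition}
\begin{proof}
Suppose first that $c_1$ and $c_2$ are even. Lemmas \ref{lem:start}, \ref{lem:vanish}(2) and \ref{lem:extend} give a $(2,4)$-approximation. Given an $(m-2,m)$-approximation with $4\mid m$, Lemma \ref{lem:frob} gives a $(2m-2,m)$-approximation. Write $2m=4\ell+4$, so that $2m-2=4\ell+2$. The obstructions to reaching $\CP^{2m-1}$ lie in stems at most $8\ell+1$. Lemmas \ref{lem:vanish}(2) and \ref{lem:extend} therefore give a $(2m-2,2m)$-approximation, and we conclude by induction.

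In general we start from a $(1,3)$-approximation, which settles $b=0$. Lemma \ref{lem:frob} gives a $(4,3)$-approximation. The next two obstructions lie in stems $1$ and $3$, so we obtain a $(4,5)$-approximation, which settles $b=1$. Lemma \ref{lem:frob} now gives a $(9,5)$-approximation, and Lemma \ref{lem:edge} with $\ell=2$ improves it to a $(9,12)$-approximation. This settles $b=2$.

From here on, an $(m-3,m)$-approximation with $4\mid m$ gives a $(2m-3,m)$-approximation by Lemma \ref{lem:frob}. Lemma \ref{lem:edge} with $4\ell+4=2m$ improves it to a $(2m-3,2m)$-approximation, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:local}]
If the bundle exists, then the condition of Theorem \ref{thm:main} holds, by integrality in $K$-theory and Lemma \ref{lem:five}. That condition implies $n<m_p$ for all $p$, by Lemma \ref{lem:bound}.

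Now assume that $n<m_p$ for all $p$. By Lemma \ref{lem:glue}, it suffices to realize $c_1,c_2$ by a map $\CP^n\to Y$ at each prime. If $\alpha,\beta\in\Z_p$, take a sum of two $p$-adic line bundles.

Otherwise write $\alpha=a+p^b\alpha_0$, with $a\in\Z_p$ and $\alpha_0\in\mathcal O_F$. If $F$ is ramified, its residue field is $\F_p$, so we may choose $\alpha_0$ in the maximal ideal. Its trace and norm are then divisible by $p$. Apply Proposition \ref{prop:odd} or \ref{prop:two} to the trace and norm of $\alpha_0$. This gives a map $\CP^{m_p-1}\to Y$ whose Chern roots are $p^b\alpha_0$ and its conjugate. Tensor it with the line bundle with first Chern class $a$, and restrict to $\CP^n$.
\end{proof}

\section{Applications to $\HP^n$ and examples}\label{sec:HP}

\subsection{Self-maps of $\HP^n$}
The maps in Lemma \ref{lem:frob} commute with complex conjugation. At odd primes this allows us to replace $\CP^\infty$ by $\HP^\infty$.

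\begin{proposition}\label{prop:HP}
Let $p$ be odd, $u\in\Z_p$ and $b\geq 0$. There is a map $\HP^{m/2-1}\to(\HP^\infty)^\wedge_p$ of degree $p^{2b}u$ for $m=p^b(p+1)$. If $p$ divides $u$, there is one for $m=2p^{b+1}$.
\end{proposition}
\begin{proof}
A map from $\HP^n$ to $Y$ lifts to $BSU(2)^\wedge_p=(\HP^\infty)^\wedge_p$. For even $m\geq 4$, define $(h,m)$-approximations using the pair $(\HP^\infty,\HP^{m/2-1})$. The proof of Lemma \ref{lem:start} applies with $m=4$. The proof of Lemma \ref{lem:extend} applies to the cell of dimension $2m$, and increases $m$ by two.

For Lemma \ref{lem:frob}, regard $L$ and $L^p$ as real plane bundles over $BO(2)$. The map $[p]$ is induced by an endomorphism of $O(2)$, and the fibrewise power maps are equivariant. So the chain of pairs $(D_r,S_r)$ is defined over $BO(2)$. Since $p$ is odd, the mod $p$ cohomology of each new pair injects into that of its double cover. The first $m$ maps in the chain are therefore still zero in cohomology.

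After $p$-completion, $D_m\simeq BO(2)$ becomes $\HP^\infty$. The cohomology of $S_m$ is the conjugation-invariant part of the cohomology of $\CP^{m-1}$. Hence the inclusion of $\HP^{m/2-1}$ lifts to $(S_m)^\wedge_p$, and the lift is a mod $p$ equivalence. As $Y$ and all $Y_h$ are $p$-complete, squares on $(D_m,S_m)$ correspond to squares on $(\HP^\infty,\HP^{m/2-1})$. So Lemma \ref{lem:frob} holds here too, and it multiplies the degree by $p^2$.

The numbers $m(h)=(p-1)h+2$ are even, so the proof of Proposition \ref{prop:odd} now applies unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FG}]
Let $p$ be odd. If $k$ is a square in $\Z_p$, it is the degree of an unstable Adams operation on $(\HP^\infty)^\wedge_p$ \cite{Sul}. Otherwise write $k=p^{2b}u$, where $u$ is a non-square unit or $\nu(u)=1$. Condition \eqref{eq:FG} implies that $a_j(k)\in\Z$ for $j\leq n$. The proof of Lemma \ref{lem:bound} then shows that $2n<p^b(p+1)$ in the first case and $2n<2p^{b+1}$ in the second. Proposition \ref{prop:HP} gives the required map.

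Now let $k$ be odd. We may assume $n\geq 2$. Then \eqref{eq:FG} for $j=2$ gives $k\equiv 1\pmod 8$, so $k$ is the square of a $2$-adic unit. It is therefore the degree of an unstable Adams operation on $(\HP^\infty)^\wedge_2$ \cite{Sul}. By Lemma \ref{lem:glue}, there is a map $\HP^n\to BSU(2)=\HP^\infty$ of degree $k$. By cellular approximation it factors through $\HP^n$.
\end{proof}

\subsection{Examples}
By Theorem \ref{thm:local}, the largest $n$ for which a pair $(c_1,c_2)$ occurs on $\CP^n$ is $\min_p m_p-1$. The table below lists some values, together with a prime at which the minimum is attained. The pair $(0,3)$ satisfies $(S_5)$ but does not occur on $\CP^5$. The pair $(5,10)$ is that of the Horrocks--Mumford bundle on $\CP^4$.
\[
\begin{array}{c|cccccc}
(c_1,c_2) & (0,1) & (0,3) & (5,10) & (0,20) & (0,80) & (0,2000)\\ \hline
\text{largest } n & 3 & 4 & 5 & 7 & 9 & 11\\
p & 2 & 2 & 3 & 2 & 5 & 11
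\end{array}
\]

\begin{thebibliography}{OSS80}
\bibitem[Ada66]{Ada} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).
\bibitem[AR76]{AR} M. F. Atiyah and E. Rees, \emph{Vector bundles on projective 3-space}, Invent. Math. 35 (1976).
\bibitem[BJS60]{BJS} M. G. Barratt, I. M. James and N. Stein, \emph{Whitehead products and projective spaces}, J. Math. Mech. 9 (1960).
\bibitem[Bou70]{Bou} A. K. Bousfield, \emph{Nice homology coalgebras}, Trans. Amer. Math. Soc. 148 (1970).
\bibitem[BK72]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem[Cra22]{Cra} M. C. Crabb, \emph{The Borsuk--Ulam property for cyclic $p$-groups}, preprint, 2022.
\bibitem[CM89]{CM} E. B. Curtis and M. Mahowald, \emph{The unstable Adams spectral sequence for $S^3$}, Contemp. Math. 96 (1989).
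\bibitem[FG73]{FG} S. Feder and S. Gitler, \emph{Mappings of quaternionic projective spaces}, Bol. Soc. Mat. Mexicana 18 (1973).
\bibitem[GS06]{GS} D. L. Gon\c{c}alves and M. Spreafico, \emph{Quaternionic line bundles over quaternionic projective spaces}, Math. J. Okayama Univ. 48 (2006).
\bibitem[Gra]{Gra} G. Granja, \emph{Self maps of $\HP^n$ via the unstable Adams spectral sequence}, preprint.
\bibitem[HM82]{HM} J. R. Harper and H. R. Miller, \emph{On the double suspension homomorphism at odd primes}, Trans. Amer. Math. Soc. 273 (1982).
\bibitem[Har74]{Har} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).
\bibitem[Hir66]{Hir} F. Hirzebruch, \emph{Topological methods in algebraic geometry}, 3rd ed., with an appendix by R. L. E. Schwarzenberger, Springer, 1966.
\bibitem[Hu23]{Hu} Y. Hu, \emph{Metastable complex vector bundles over complex projective spaces}, Trans. Amer. Math. Soc. 376 (2023).
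\bibitem[Kre99]{Kre} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[Mah75]{Mah} M. Mahowald, \emph{On the double suspension homomorphism}, Trans. Amer. Math. Soc. 214 (1975).
\bibitem[McG82]{McG} C. A. McGibbon, \emph{Self-maps of projective spaces}, Trans. Amer. Math. Soc. 271 (1982).
\bibitem[Mey98]{Mey} D. M. Meyer, \emph{$\Z/p$-equivariant maps between lens spaces and spheres}, Math. Ann. 312 (1998).
\bibitem[Mil84]{Mil} H. R. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984); correction, 121 (1985).
\bibitem[OSS80]{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.
\bibitem[Opi24]{Opie} M. Opie, \emph{Complex rank 3 vector bundles on $\CP^5$}, Adv. Math. 455 (2024).
\bibitem[PS25]{PS} J. S. Pedersen and A. Senger, \emph{Splitting the Madsen--Tillmann spectra $MT\theta_n$}, arXiv preprint, 2025.
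\bibitem[Rav86]{Rav} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
\bibitem[Ree78]{Rees} E. Rees, \emph{Some rank two bundles on $P_n\mathbb{C}$ whose Chern classes vanish}, in Lecture Notes in Math. 683, Springer, 1978.
\bibitem[Smi78]{Smi} L. Smith, \emph{Complex 2-plane bundles over $\CP(n)$}, Manuscripta Math. 24 (1978).
\bibitem[Sto89]{Sto} S. Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. 64 (1989).
\bibitem[Sul05]{Sul} D. Sullivan, \emph{Geometric topology: localization, periodicity and Galois symmetry. The 1970 MIT notes}, Springer, 2005.
\bibitem[Swi79]{Swi} R. M. Switzer, \emph{Complex 2-plane bundles over complex projective space}, Math. Z. 168 (1979).
\end{thebibliography}
\end{document}
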